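\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,fullpage}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\title{The leading bits of the permanent in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that approximates the permanent of an arbitrary nonnegative $n\times n$ matrix to relative error $2^{-k}$ in time $2^{O((n+k)/\sqrt{\log n})}$, up to a factor polynomial in the input length. The same holds for the hafnian. In particular, even the exponentially small relative error $2^{-n}$ can be reached in subexponential time.

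The algorithm truncates the Taylor series of a polynomial that interpolates through a sequence of sparse approximations of the matrix. This reduces the problem to tensor networks with $O(n+k)$ wires, to which the contraction algorithm from the recent refutation of the Exponential Time Hypothesis applies. As an application, we count perfect matchings exactly in subexponential time in every $n$-vertex graph, however dense, that has $2^{o(n\sqrt{\log n})}$ of them.
\end{abstract}

\maketitle

\section{Introduction}
The permanent is a benchmark both for exact and for approximate counting. The known exact algorithms need exponential time. The known approximation algorithms for general nonnegative matrices are either randomized, with a cost that grows polynomially in the inverse of the error, or deterministic, with an error that is nearly exponential in the order of the matrix.

This leaves two natural questions. Can the permanent be approximated deterministically, say within a factor $2$, in subexponential time? And can any algorithm, randomized or not, produce a linear number of its leading bits in subexponential time? We answer both in the affirmative, also for perfect matchings in non-bipartite graphs.

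\subsection{The permanent and the hafnian}
Let $A$ be a real symmetric matrix of even order $n$. Its \emph{support} is the graph $G=(V,E)$ on $V=\{1,\ldots,n\}$ whose edges are the pairs $e=\{u,v\}$, $u\neq v$, with $A_e:=A_{uv}\neq0$. The \emph{hafnian} of $A$ is
\[
\haf(A)=\sum_{M}\prod_{e\in M}A_e,
\]
where $M$ runs over the perfect matchings of $G$. For every square matrix $B$ we have $\per(B)=\haf\left(\begin{smallmatrix}0&B\\B^{T}&0\end{smallmatrix}\right)$, so the permanent is the bipartite case.

\subsubsection*{Exact algorithms}
Computing the permanent is \#P-hard~\cite{Val79}. Ryser's formula~\cite{Rys63} evaluates it with $2^n\poly(n)$ operations, and Bj\"orklund~\cite{Bjo12} obtained the corresponding bound $2^{n/2}\poly(n)$ for the hafnian. The bases of these exponentials were lowered only recently~\cite{Cur26,Per26,PM26}. For the permanent, \cite{Per26} achieves $1.9845^n$.

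\subsubsection*{Approximation algorithms}
Fully polynomial randomized approximation schemes exist for nonnegative permanents~\cite{JSV04} and for counting perfect matchings in general graphs~\cite{OAIa}. At relative error $2^{-n}$ their running time is exponential.

The factor achievable for the permanent in deterministic polynomial time went from $\eu^n$~\cite{LSW00} to $2^{n/2}$~\cite{AR19}, and recently to $(1+\varepsilon)^n$~\cite{DJ26} and $\exp(O(n(\log\log n)^2/\log n))$~\cite{KLM26}. More generally, Kudria, Luo and Majid~\cite{KLM26} obtain a factor $\exp(O(n/r))$ in time $\exp(O(r\log^2r))$ times a polynomial. This gives a constant factor only when $r$ is of order $n$, and it is then slower than exact evaluation. For the hafnian, a factor $512^n$ is obtained in~\cite{OAIb}. Fast deterministic algorithms with small relative error are known under density assumptions~\cite{Bar17,Yi26}, but we know of no published one for all nonnegative matrices that runs in time $2^{o(n)}$.

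\subsubsection*{Subexponential counting}
The Exponential Time Hypothesis (ETH) and its counting version \#ETH were refuted in recent preprints~\cite{OAIc,Cla26,MP26}. In particular, a tensor network with $\sigma$ Boolean wires and moderate degrees can be contracted in time $2^{O(\sigma/\sqrt{\log\sigma})}$~\cite{OAIc}. This does not apply directly to dense matrices: a perfect matching of a dense graph takes $\Theta(n\log n)$ bits to describe, and the saving in the exponent is only $\sqrt{\log n}$. Dense problems therefore have to be sparsified first, as was done for deciding directed Hamiltonicity in~\cite{Ham26}.

\subsubsection*{Our algorithm}
After rescaling $A$, we compute matrices $0=A^{(0)},A^{(1)},\ldots,A^{(I)}=A$. The matrix $A^{(i)}$ has $O(8^in)$ nonzero entries and approximates $A$ with error of order $2^{-i}$ in a suitable norm. We then consider the polynomial
\begin{equation}\label{eq:intro f}
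f(t)=\haf\Big(\sum_{i=1}^I t^i\big(A^{(i)}-A^{(i-1)}\big)\Big),\qquad f(1)=\haf(A).
\end{equation}
The differences decay geometrically in norm, and for nonnegative $A$ we deduce that $|f(t)|\le 2^{O(n)}\haf(A)$ on the disk $|t|\le3/2$. Hence the Taylor polynomial of $f$ of order $O(n+k)$ determines $\haf(A)$ up to relative error $2^{-k}$.

The terms of this Taylor polynomial have short descriptions. An edge taken from the $i$th difference costs $O(i)$ bits, in an amortized sense, and it also contributes $i$ to the degree in $t$. So a term of degree $O(n+k)$ is described by $O(n+k)$ bits, and these bits become the wires of a tensor network.

Several ideas here have precedents. Approximation by Taylor truncation is the basis of Barvinok's interpolation method~\cite{Bar16}, although we take no logarithm and need no zero-free region. Giving expensive terms a higher power of the variable, so that the order of truncation pays for their enumeration, is a device used by Bencs and Regts~\cite{BR25} for sink-free orientations. The rescaling follows the scaling and entropy approach of~\cite{LSW00,AOV18,OAIb}. Our bound on signed hafnians extends an argument of Gurvits~\cite{Gur05}; the extra work lies in handling the odd cuts of non-bipartite graphs.

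\subsection{Our contributions}
Matrices have rational entries and are listed in full, $L$ denotes the length of the input, and running times count bit operations. We write $|A|$ for the entrywise absolute value of $A$, and $\log$ is the binary logarithm.

\subsection*{Approximation}
Our main result allows entries of both signs.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a symmetric matrix $A$ of even order $n$ and an integer $k\geq1$, computes a rational number $Z$ with
\[
|Z-\haf(A)|\le 2^{-k}\haf(|A|)
\]
in time $\poly(L)\cdot2^{O((n+k)/\sqrt{\log n})}$.
\end{theorem}

For nonnegative matrices the error is relative, which answers the two questions above.

\begin{corollary}\label{cor:per}
The permanent of a nonnegative matrix of order $n\geq 2$, and the hafnian of a nonnegative symmetric matrix of even order $n$, can be approximated deterministically to relative error $\varepsilon\in(0,1)$ in time
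\[
\poly(L)\cdot 2^{O(n/\sqrt{\log n})}\cdot(1/\varepsilon)^{O(1/\sqrt{\log n})}.
\]
For $\varepsilon=2^{-O(n)}$ this is $\poly(L)\cdot2^{O(n/\sqrt{\log n})}$.
\end{corollary}

The same bound holds for the number of matchings of any given size $j$ in an $n$-vertex graph. Indeed, add $n-2j$ vertices and join each of them to all the original ones. The new graph has $(n-2j)!$ perfect matchings for each such matching.

\subsection*{Exact counting}
The cost depends so mildly on the precision that we can often afford to compute all bits of the answer.

\begin{corollary}\label{cor:exact}
The number $N$ of perfect matchings of an $n$-vertex graph can be computed exactly and deterministically in time $2^{O((n+\log(N+1))/\sqrt{\log n})}$. In particular, the time is $2^{o(n)}$ whenever $N=2^{o(n\sqrt{\log n})}$.
\end{corollary}

\begin{proof}
We may assume that $n$ is even. Theorem~\ref{thm:main} with $k=1$ gives $Z_1\in[N/2,3N/2]$. If $Z_1=0$, then $N=0$. Otherwise apply the theorem again with $k=\lceil\log Z_1\rceil+3$. The error is now at most $1/4$, so rounding gives $N$.
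\end{proof}

\subsection*{A reduction to tensor networks}
Theorem~\ref{thm:main} is deduced from the following reduction, whose proof does not use the refutation of ETH. Tensor networks and their values are defined in Section~\ref{sec:prel}.

\begin{theorem}\label{thm:reduction}
Given a symmetric matrix $A$ of even order $n$ and an integer $1\le k\le n^2$, one can construct deterministically, in time $\poly(L)\cdot2^{O(n^{2/3}\log^2n)}$, a positive integer $Q$ and tensor networks $\cN_1,\ldots,\cN_R$ such that
\[
\Big|\frac1Q\sum_{j=1}^R\val(\cN_j)-\haf(A)\Big|\le2^{-k}\haf(|A|).
\]
Each network has at most $\lceil n^{1/3}\rceil$ nodes, $O(n+k)$ wires, and $O(n^{2/3}\log^2n)$ wires at each node. The table entries and $Q$ have $\poly(L)$ bits.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} relies on two results from recent preprints, quoted below as Theorems~\ref{thm:contraction} and~\ref{thm:entropy}. For the permanent, classical results can replace the second. Something like the first is unavoidable. A graph with $O(n)$ edges has $2^{O(n)}$ perfect matchings, so Corollary~\ref{cor:exact} itself contradicts \#ETH, by a theorem of Curticapean~\cite{Cur18}.

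We do not obtain a deterministic polynomial-time approximation scheme. Nor do we evaluate all permanents exactly in subexponential time, since this needs $k$ of order $n\log n$. Both problems remain open.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:prel} states the results that we use. In Section~\ref{sec:scaling} we rescale the matrix, and in Section~\ref{sec:sparse} we construct its sparse approximations. Section~\ref{sec:algorithm} analyzes the polynomial~\eqref{eq:intro f} and proves Theorems~\ref{thm:reduction} and~\ref{thm:main}.

\section{Preliminaries}\label{sec:prel}
Throughout, $m=n/2$ and $M$ denotes a perfect matching of $G$. We identify a symmetric matrix supported on $G$ with a vector indexed by $E$. For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one end in $S$. If $|S|$ is odd, then $|M\cap\delta(S)|\geq1$ for every $M$. A family of sets is \emph{laminar} if any two members are disjoint or nested. A laminar family of subsets of $V$, each of size at least $2$, has fewer than $n$ members.

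\subsection{Tensor networks}
A \emph{tensor network} $\cN$ is a loopless multigraph, whose vertices and edges are called \emph{nodes} and \emph{wires}, together with a table $T_p\colon\{0,1\}^{W_p}\to\mathbb Z$ for each node $p$. Here $W_p$ is the set of wires at $p$. If $W$ is the set of all wires, the \emph{value} of $\cN$ is
\[
\val(\cN)=\sum_{X\in\{0,1\}^W}\prod_pT_p(X|_{W_p}).
\]
Tables are listed explicitly, and $|\cN|$ denotes the length of the description of $\cN$.

\begin{theorem}[{\cite[Theorem D.1]{OAIc}}]\label{thm:contraction}
Let $\sigma\geq2$ be an integer. Suppose that $\cN$ has at most $\sigma$ nodes, at most $\sigma$ wires, and at most $\sigma^{9/10}$ wires at each node, and that all table entries lie in $\{0,1\}$. Then $\val(\cN)$ can be computed deterministically in time $\poly(\sigma+|\cN|)\cdot2^{O(\sigma/\sqrt{\log\sigma})}$.
\end{theorem}

The cited theorem treats bipartite networks with $O(\sigma)$ wires and computes the value modulo a power of $2$; we follow its restatements in~\cite[Theorem 4]{SS26} and~\cite[Lemma 3.4]{Path26}. To get the version above, subdivide every wire by a node that tests equality, and take the modulus $2^{\sigma+1}$.

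\begin{lemma}\label{lem:integer}
Suppose that $\cN$ satisfies the size conditions of Theorem~\ref{thm:contraction}, has $K$ nodes, and has table entries of absolute value at most $2^B$, where $B\geq1$. Then $\val(\cN)$ can be computed deterministically in time
\[
\poly(\sigma+B+|\cN|)\cdot\big(O(\log(\sigma B))\big)^K\cdot2^{O(\sigma/\sqrt{\log\sigma})}.
\]
\end{lemma}

\begin{proof}
We have $|\val(\cN)|\le2^{\sigma+KB}$. By the Chinese remainder theorem it suffices to find the value modulo each of the first $\sigma+KB+2$ primes. Such a prime has $J=O(\log(\sigma B))$ bits. Replace all entries by their least nonnegative residues, and write each resulting table as $\sum_{j<J}2^jT_{p,j}$, where $T_{p,j}$ has entries in $\{0,1\}$. The value is linear in each table. It is therefore an explicit linear combination of the values of $J^K$ networks to which Theorem~\ref{thm:contraction} applies.
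\end{proof}

\subsection{Perfect matchings and sparsifiers}
We use Edmonds' weighted matching algorithm together with its dual solution.

\begin{theorem}[{\cite{Edm65}, see \cite[Chapter 26]{Sch03}}]\label{thm:edmonds}
Let $G$ have a perfect matching and let $c\in\mathbb Z^E$. In polynomial time one can find a perfect matching maximizing $\sum_{e\in M}c_e$, a laminar family $\Omega$ of odd subsets of $V$ of size at least $3$, and rationals $\pi_v$ $(v\in V)$ and $\pi_S\geq0$ $(S\in\Omega)$ such that
\[
c_e\le\pi_u+\pi_v-\sum_{S\in\Omega:\,e\in\delta(S)}\pi_S\quad\text{for all }e=\{u,v\}\in E,
\qquad
\sum_v\pi_v-\sum_S\pi_S=\max_M\sum_{e\in M}c_e.
\]
All the numbers $\pi_v,\pi_S$ are $O(n\max_e|c_e|)$ in absolute value.
\end{theorem}

To see the last assertion, run the primal-dual algorithm on the nonnegative costs $\max_{e'}c_{e'}-c_e$, starting from the zero dual solution. A dual step of size $\eta$ changes each variable by at most $\eta$. It raises the dual objective by at least $\eta$, and that objective never exceeds $n\max_e|c_e|$.

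The next result is the lower bound in the main theorem of~\cite{OAIb}. For bipartite graphs it follows from the inequalities of Schrijver and Gurvits~\cite{Sch98,Gur11}. We use the convention $0\ln0=0$.

\begin{theorem}[\cite{OAIb}]\label{thm:entropy}
Let $\xi\in[0,1]^E$ be a convex combination of indicator vectors of perfect matchings of $G$. There is a random perfect matching with edge marginals $\xi$ whose entropy, measured with natural logarithms, is at least
\[
-\sum_e\xi_e\ln\xi_e+2\sum_e(1-\xi_e)\ln(1-\xi_e).
\]
\end{theorem}

Let $w\in\mathbb R_{>0}^E$. By Jensen's inequality, $\ln\haf(w)$ is at least $\sum_e\xi_e\ln w_e$ plus the entropy of this random matching. Since $-(1-x)\ln(1-x)\le x$ on $[0,1]$ and $\sum_e\xi_e=m$, we obtain
\begin{equation}\label{eq:entropy}
\sum_e\xi_e\log\frac{w_e}{\xi_e}\le\log\haf(w)+2m\log\eu.
\end{equation}

Finally, we need the sparsifiers of Batson, Spielman and Srivastava.

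\begin{theorem}[\cite{BSS12}]\label{thm:bss}
Given a graph $H$ on $N$ vertices with positive rational edge weights $h$, and a rational $\eta\in(0,1)$, one can compute in deterministic polynomial time nonnegative rational edge weights $h'$, of which $O(N/\eta^2)$ are nonzero, such that for all $\psi\in\mathbb R^{V(H)}$,
\[
\Big|\sum_{pq\in E(H)}(h_{pq}-h'_{pq})\,|\psi_p-\psi_q|^2\Big|\le\eta\sum_{pq\in E(H)}h_{pq}\,|\psi_p-\psi_q|^2.
\]
\end{theorem}

Splitting $\psi$ into real and imaginary parts shows that the inequality also holds for complex $\psi$.

\section{Scaling}\label{sec:scaling}
If $G$ has no perfect matching, then $\haf(A)=0$, and this is detected in polynomial time. From now on we assume that $G$ has one, and we put $w=|A|$.

For a permanent one would rescale rows and columns to make the matrix doubly stochastic. In a general graph we also need a scaling factor for each member of a laminar family of odd sets.

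\begin{proposition}\label{prop:scaling}
In time $\poly(L)$ one can compute a laminar family $\cL$ of odd subsets of $V$ and integers $y_v$ $(v\in V)$ and $z_S\geq1$ $(S\in\cL)$, all of absolute value at most $\poly(L)$, with the following properties. For $e=\{u,v\}\in E$ put
\[
d(e)=|\{S\in\cL:e\in\delta(S)\}|,\qquad g_e=y_u+y_v-\sum_{S\in\cL:\,e\in\delta(S)}z_S,\qquad a_e=2^{-g_e}A_e,
\]
and let $Y=\sum_vy_v-\sum_Sz_S$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sum_e2^{d(e)}|a_e|\le n$;
\item $2^Y\le2^{6n}\haf(w)$.
\end{enumerate}
\end{proposition}

The proof uses the following lemma, which we establish in the next subsection.

\begin{lemma}\label{lem:greedy}
In time $\poly(L)$ one can compute $c\in\mathbb Z^E$ with $\max_e|c_e|=O(L)$ such that
\[
\sum_e2^{-c_e}w_e\le n\qquad\text{and}\qquad\max_M\sum_{e\in M}c_e\le\log\haf(w)+3n.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:scaling}]
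Apply Theorem~\ref{thm:edmonds} to the vector $c$ from Lemma~\ref{lem:greedy}, and set
\[
y_v=\lceil\pi_v\rceil,\qquad\cL=\{S\in\Omega:\pi_S\geq2\},\qquad z_S=\lfloor\pi_S\rfloor-1\quad(S\in\cL).
\]
We have $z_S\le\pi_S-1$ for $S\in\cL$, and $\pi_S\geq0$ for the other members of $\Omega$. Thus $g_e\geq c_e+d(e)$. It follows that $2^{d(e)}|a_e|\le2^{-c_e}w_e$, which gives (i).

Rounding raises each $\pi_v$ by less than $1$. Replacing $\pi_S$ by $z_S$, or by $0$ if $S\notin\cL$, lowers it by less than $2$. Since $|\Omega|<n$, we get
\[
Y\le\max_M\sum_{e\in M}c_e+3n\le\log\haf(w)+6n,
\]
which is (ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:greedy}}
Let $T$ be the power of $2$ with $n\le T<2n$. We choose perfect matchings $M_1,\ldots,M_T$ one after another, penalizing edges that have been used before. For $0\le j\le T$, let $N^{(j)}_e$ be the number of matchings among $M_1,\ldots,M_j$ that contain $e$, and put
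\[
c^{(j)}_e=\Big\lceil\log\frac{w_e}{1+N^{(j)}_e}\Big\rceil,\qquad\gamma_j=\max_M\sum_{e\in M}c^{(j)}_e.
\]
For $j<T$, let $M_{j+1}$ attain the maximum $\gamma_j$; it is found by Theorem~\ref{thm:edmonds}. Write $N_e=N^{(T)}_e$ and $\xi_e=N_e/T$. Then $\xi$ is the average of the indicator vectors of $M_1,\ldots,M_T$.

The sequence $\gamma_j$ is nonincreasing. The successive uses of an edge $e$ have denominators $1,2,\ldots,N_e$. Therefore
\[
T\gamma_T\le\sum_{j=0}^{T-1}\gamma_j\le Tm+\sum_eN_e\log w_e-\sum_e\log(N_e!).
\]
Using $N_e!\geq(N_e/\eu)^{N_e}$ and then~\eqref{eq:entropy}, we obtain
\[
\gamma_T+m\log T\le m+m\log\eu+\sum_e\xi_e\log\frac{w_e}{\xi_e}\le\log\haf(w)+(1+3\log\eu)m.
\]
Now set $c_e=c^{(T)}_e+\log T$. Since $1+3\log\eu<6$, the second inequality of the lemma holds. For the first,
\[
\sum_e2^{-c_e}w_e\le\sum_e\frac{1+N_e}{T}=\frac{|E|}{T}+m\le n.
\]
Finally, $|c_e|=O(L)$ because $|\log w_e|=O(L)$ and $n\le L$.\qed

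\section{Sparse approximations}\label{sec:sparse}
Fix the data of Proposition~\ref{prop:scaling}. For an edge $e$, let $S(e)$ be the smallest member of $\cL\cup\{V\}$ that contains both ends of $e$. For $b\in\mathbb C^E$ define
\begin{equation}\label{eq:norm}
\|b\|=\max_{\alpha,\beta}\Big|\sum_{e=\{u,v\}\in E,\ u<v}b_e\,\alpha_{u,S(e)}\,\beta_v\Big|.
\end{equation}
The maximum is over all complex numbers $\alpha_{u,S}$ and $\beta_v$ of modulus at most $1$, indexed by $u,v\in V$ and $S\in\cL\cup\{V\}$. This expression is homogeneous, obeys the triangle inequality, and satisfies $\|b\|\le\sum_e|b_e|$. When $\cL$ is empty, it is a form of the cut norm.

\subsection{A bound for the hafnian}
For $b\in\mathbb C^E$, let $2^gb$ denote the vector with entries $2^{g_e}b_e$. In particular, $2^ga=A$.

\begin{lemma}\label{lem:bound}
For every $b\in\mathbb C^E$ we have $|\haf(2^gb)|\le2^Y\big(2\eu\|b\|/n\big)^m$.
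\end{lemma}

\begin{proof}
A perfect matching covers each vertex once, so
\begin{equation}\label{eq:penalty}
\haf(2^gb)=2^Y\sum_M\prod_{e\in M}b_e\prod_{S\in\cL}2^{-z_S(|M\cap\delta(S)|-1)}.
\end{equation}
For $0<r<1$, a random point $\zeta$ of the unit circle with the Poisson density $(1-r^2)/|1-r\zeta|^2$ satisfies $\E\,\zeta^j=r^j$ for all integers $j\geq0$. Take independent such points $\zeta_S$, $S\in\cL$, with $r=2^{-z_S}$. Since $|M\cap\delta(S)|-1\geq0$ for every $M$, we can rewrite~\eqref{eq:penalty} as
\begin{equation}\label{eq:phases}
\haf(2^gb)=2^Y\,\E\Big[\haf(b^\zeta)\prod_{S\in\cL}\zeta_S^{-1}\Big],\qquad\text{where }b^\zeta_e=b_e\prod_{S\in\cL:\,e\in\delta(S)}\zeta_S.
\end{equation}

Next fix $\zeta$, and let $\theta_v$, $v\in V$, be independent uniform signs. We use the polarization identity (compare~\cite{Gly10,Kan08})
\begin{equation}\label{eq:polar}
\haf(b^\zeta)=\frac1{m!}\,\E\Big[\Big(\sum_{e=\{u,v\}\in E}b^\zeta_e\theta_u\theta_v\Big)^m\prod_{v\in V}\theta_v\Big].
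\end{equation}
To verify it, expand the power. A sequence of $m$ edges survives the expectation only if it covers every vertex an odd number of times. As $2m=n$, this means that the edges form a perfect matching, and each perfect matching arises in $m!$ orders.

With all products taken over $S'\in\cL$, define
\[
\beta_v=\theta_v\prod_{S'\ni v}\zeta_{S'},\qquad\alpha_{u,S}=\beta_u\prod_{S'\supseteq S}\zeta_{S'}^{-2}.
\]
By laminarity, the members of $\cL$ that contain both ends of $e=\{u,v\}$ are exactly those that contain $S(e)$. Hence $b^\zeta_e\theta_u\theta_v=b_e\,\alpha_{u,S(e)}\,\beta_v$. The sum in~\eqref{eq:polar} therefore has modulus at most $\|b\|$, and
\[
|\haf(b^\zeta)|\le\|b\|^m/m!\le(\eu\|b\|/m)^m.
\]
Substituting this into~\eqref{eq:phases} proves the lemma.
\end{proof}

\subsection{Constructing the approximations}
We now approximate $a$ in the norm~\eqref{eq:norm} by vectors with few nonzero entries.

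\begin{proposition}\label{prop:sparse}
Let $I=\lceil\log n\rceil$. In time $\poly(L)$ one can compute vectors $a^{(0)},\ldots,a^{(I)}\in\mathbb Q^E$ with $a^{(0)}=0$ and $a^{(I)}=a$ such that, for each $i$, the vector $a^{(i)}$ has $O(8^in)$ nonzero entries and
\[
\|a-a^{(i)}\|\le2^{1-i}n.
\]
\end{proposition}

\begin{proof}
The case $i=0$ follows from Proposition~\ref{prop:scaling}(i), and the case $i=I$ from $|E|\le n^2\le8^In$. Let $0<i<I$ and put $E_i=\{e\in E:d(e)\le i\}$. By Proposition~\ref{prop:scaling}(i),
\begin{equation}\label{eq:deep}
\sum_{e\notin E_i}|a_e|\le2^{-i}n.
\end{equation}

We form a weighted bipartite graph $H$. For each $e=\{u,v\}\in E_i$ with $u<v$, it has an edge of weight $h_e=|a_e|$ from the left vertex $(u,S(e),\sgn a_e)$ to the right vertex $v$. The members of $\cL\cup\{V\}$ that contain $u$ form a chain, and $e$ lies in $\delta(S)$ for every member $S$ of this chain that is smaller than $S(e)$. Thus $S(e)$ is one of the $i+1$ smallest members of the chain. Consequently $H$ has at most $2(i+1)n+n$ vertices.

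Apply Theorem~\ref{thm:bss} to $H$ with $\eta=2^{-i}$. Put $a^{(i)}_e=\sgn(a_e)h'_e$ for $e\in E_i$, and $a^{(i)}_e=0$ otherwise. This vector has $O((2i+3)4^in)=O(8^in)$ nonzero entries.

To bound the error, let $\alpha,\beta$ be as in~\eqref{eq:norm}. For $e=\{u,v\}\in E_i$ with $u<v$, write $\phi_e=\sgn(a_e)\alpha_{u,S(e)}$. This number depends only on the left end of the corresponding edge of $H$. Consider the two vectors $\psi$ that take these values on the left vertices, and the values $\overline{\beta_v}$, respectively $-\overline{\beta_v}$, on the right vertices. We have
\[
4\operatorname{Re}(\phi_e\beta_v)=|\phi_e+\overline{\beta_v}|^2-|\phi_e-\overline{\beta_v}|^2,
\qquad
|\phi_e+\overline{\beta_v}|^2+|\phi_e-\overline{\beta_v}|^2\le4.
\]
Using the guarantee of Theorem~\ref{thm:bss} for both vectors, we get
\[
\Big|\operatorname{Re}\sum_{e\in E_i}(a_e-a^{(i)}_e)\,\alpha_{u,S(e)}\,\beta_v\Big|
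=\Big|\sum_{e\in E_i}(h_e-h'_e)\operatorname{Re}(\phi_e\beta_v)\Big|
\le\eta\sum_{e\in E_i}h_e\le2^{-i}n.
\]
We may multiply all $\beta_v$ by a common number of modulus $1$, so the same bound holds without taking the real part. Adding~\eqref{eq:deep} completes the proof.
\end{proof}

\section{The algorithm}\label{sec:algorithm}
For $1\le i\le I$ put $b^{(i)}=a^{(i)}-a^{(i-1)}$. By Proposition~\ref{prop:sparse} there is an absolute constant $C$ such that
\begin{equation}\label{eq:levels}
\|b^{(i)}\|\le6\cdot2^{-i}n\qquad\text{and}\qquad|\{e:b^{(i)}_e\neq0\}|\le C8^in.
\end{equation}
Define
\[
b(t)=\sum_{i=1}^It^ib^{(i)},\qquad f(t)=\haf\big(2^gb(t)\big)=\sum_{j\geq0}f_jt^j.
\]
This is the polynomial~\eqref{eq:intro f} with $A^{(i)}=2^ga^{(i)}$. Since $b(1)=a$, we have $f(1)=\haf(A)$.

\subsection{Truncating the Taylor series}
We first determine how many coefficients of $f$ are needed.

\begin{lemma}\label{lem:truncate}
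Let $\Lambda=2(k+10n+1)$. Then $\big|\haf(A)-\sum_{j\le\Lambda}f_j\big|\le2^{-k}\haf(w)$.
\end{lemma}

\begin{proof}
For $|t|\le3/2$, the first bound in~\eqref{eq:levels} gives $\|b(t)\|\le6n\sum_{i\geq1}(3/4)^i=18n$. By Lemma~\ref{lem:bound} and Proposition~\ref{prop:scaling}(ii),
\[
|f(t)|\le2^Y(36\eu)^{n/2}\le2^{6n}\,10^n\haf(w)\le2^{10n}\haf(w).
\]
Cauchy's estimate now yields $|f_j|\le(2/3)^j\,2^{10n}\haf(w)$. Since $(2/3)^2<1/2$,
\[
\sum_{j>\Lambda}|f_j|\le2\,(2/3)^\Lambda\,2^{10n}\haf(w)\le2^{-k}\haf(w).\qedhere
\]
\end{proof}

\subsection{Encoding the Taylor polynomial}
A \emph{labeled edge} is a pair $(e,i)$ with $b^{(i)}_e\neq0$. Its \emph{level} is $i$, and its ends are those of $e$. Let $D$ be a positive common denominator of the numbers $2^{g_e}b^{(i)}_e$, and give $(e,i)$ the integer weight $D\,2^{g_e}b^{(i)}_e$. Both $D$ and these weights have $\poly(L)$ bits.

For a set $F$ of labeled edges, let $\omega(F)$ be the product of their weights and $\ell(F)$ the sum of their levels. Call $F$ \emph{perfect} if every vertex is an end of exactly one member of $F$. A perfect set has $m$ members, so expanding the hafnian gives
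\begin{equation}\label{eq:expand}
D^m\sum_{j\le\Lambda}f_j=\sum_{F\text{ perfect},\ \ell(F)\le\Lambda}\omega(F).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Put $Q=D^m$. By Lemma~\ref{lem:truncate}, it suffices to write the right-hand side of~\eqref{eq:expand} as a sum of values of networks with the stated properties.

Partition $V$ into $K=\lceil n^{1/3}\rceil$ groups $V_1,\ldots,V_K$, each of size at most $s=\lceil n^{2/3}\rceil$. Let $\mathcal E_{pq}=\mathcal E_{qp}$ be the set of labeled edges with one end in $V_p$ and the other in $V_q$, where $p=q$ is allowed. A \emph{profile} is a symmetric array $\lambda=(\lambda_{pq})$ of nonnegative integers such that
\begin{equation}\label{eq:profile}
\sum_{p\le q}\lambda_{pq}\le\Lambda\qquad\text{and}\qquad\sum_{q=1}^K\lambda_{pq}\le sI\quad\text{for every }p.
\end{equation}
For each $F$ in~\eqref{eq:expand}, the numbers $\ell(F\cap\mathcal E_{pq})$ form a profile, because at most $s$ members of $F$ meet $V_p$ and each has level at most $I$. Since $k\le n^2$, there are at most $(\Lambda+1)^{K^2}=2^{O(n^{2/3}\log n)}$ profiles. We construct one network for each of them.

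Fix a profile $\lambda$ and let
\[
\cF_{pq}=\{F\subseteq\mathcal E_{pq}:\ell(F)=\lambda_{pq}\}.
\]
If one of these families is empty, the profile contributes nothing and we discard it. Otherwise put $r_{pq}=\lceil\log|\cF_{pq}|\rceil$, and assign distinct strings of $r_{pq}$ bits to the members of $\cF_{pq}$.

The network $\cN_\lambda$ has nodes $1,\ldots,K$ and $r_{pq}$ wires between $p$ and $q$ for $p<q$. Its table $T_p$ is defined as follows. If, for some $q\neq p$, the string on the wires between $p$ and $q$ is not assigned to a member of $\cF_{pq}$, the entry is $0$. Otherwise the strings specify sets $F_{pq}\in\cF_{pq}$ for all $q\neq p$, and the entry is
\[
\sum_{F_{pp}\in\cF_{pp}}\mathbf 1\Big[\text{each }v\in V_p\text{ is an end of exactly one member of }\bigcup_{q=1}^KF_{pq}\Big]\prod_{q\geq p}\omega(F_{pq}).
\]
The $K$ indicators together say that $F=\bigcup_{p\le q}F_{pq}$ is perfect, and the product of the $K$ weights is $\omega(F)$. Hence $\val(\cN_\lambda)$ is the sum of $\omega(F)$ over the perfect sets $F$ with profile $\lambda$. Summing over $\lambda$ gives the right-hand side of~\eqref{eq:expand}.

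Next we count the wires. Let $\mu_{pq}=\sum_{(e,i)\in\mathcal E_{pq}}16^{-i}$. Then
\[
|\cF_{pq}|\,16^{-\lambda_{pq}}\le\sum_{F\subseteq\mathcal E_{pq}}16^{-\ell(F)}=\prod_{(e,i)\in\mathcal E_{pq}}(1+16^{-i})\le\eu^{\mu_{pq}},
\]
so $r_{pq}\le4\lambda_{pq}+2\mu_{pq}+1$. The second bound in~\eqref{eq:levels} gives
\[
\sum_{p\le q}\mu_{pq}\le\sum_{i\geq1}C8^in\,16^{-i}=Cn.
\]
The total number of wires is therefore at most $4\Lambda+2Cn+K^2=O(n+k)$.

To bound the number of wires at a node we use a cruder estimate. There are fewer than $n^3$ labeled edges, and a member of $\cF_{pq}$ has at most $\lambda_{pq}$ elements. So $|\cF_{pq}|\le n^{3\lambda_{pq}}$, and by~\eqref{eq:profile},
\[
\sum_{q=1}^Kr_{pq}\le3sI\log n+K=O(n^{2/3}\log^2n).
\]
The same estimate shows that the families $\cF_{pq}$ can be listed, and the tables filled in, in time $\poly(L)\cdot2^{O(n^{2/3}\log^2n)}$. Each table entry is a sum of $2^{O(n^{2/3}\log^2n)}$ products of at most $s$ weights, so it has $\poly(L)$ bits.
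\end{proof}

It remains to contract the networks. The whole procedure is summarized in Algorithm~\ref{alg:haf}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hafnian can be computed exactly in time $2^n\poly(L)$ by dynamic programming over vertex subsets. This is within the claimed bound if $n$ is bounded, if $k>n\sqrt{\log n}$, or if $L>2^n$. So assume that $n$ is large, $k\le n\sqrt{\log n}$ and $L\le2^n$.

Construct the networks of Theorem~\ref{thm:reduction}. Choose an integer $\sigma=O(n+k)$ that is at least $n$ and at least the number of wires in each network. For large $n$, every node has $O(n^{2/3}\log^2n)\le\sigma^{9/10}$ wires, so Lemma~\ref{lem:integer} applies with $K\le\lceil n^{1/3}\rceil$ and $B=\poly(L)$. As $L\le2^n$, the middle factor in its running time is $(O(n))^K=2^{O(n^{1/3}\log n)}$. The number of networks and their description lengths are at most $\poly(L)\cdot2^{O(n^{2/3}\log^2n)}$. We can thus compute $Z=Q^{-1}\sum_j\val(\cN_j)$ exactly in time
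\[
\poly(L)\cdot2^{O(n^{2/3}\log^2n)}\cdot2^{O(\sigma/\sqrt{\log\sigma})}=\poly(L)\cdot2^{O((n+k)/\sqrt{\log n})}.
\]
By Theorem~\ref{thm:reduction}, this number has the required accuracy.
\end{proof}

\begin{algorithm}[H]
\caption{$\textsc{Hafnian}(A,k)$}\label{alg:haf}
\begin{algorithmic}[1]
\Require a symmetric matrix $A$ of even order $n$ and an integer $k\geq1$
\Ensure $|Z-\haf(A)|\le2^{-k}\haf(|A|)$
\State \textbf{if} the support of $A$ has no perfect matching \textbf{then return} $Z=0$
\State \textbf{if} $n$ is small, $k>n\sqrt{\log n}$ or $L>2^n$ \textbf{then return} $Z=\haf(A)$, computed exactly
\State Compute $\cL$, $g$ and $a$ \Comment{Proposition~\ref{prop:scaling}}
\State Compute $a^{(0)},\ldots,a^{(I)}$, the labeled edges and $D$ \Comment{Proposition~\ref{prop:sparse}}
\State $\Lambda\gets2(k+10n+1)$, \quad $Z\gets0$
\For{each profile $\lambda$ for which all $\cF_{pq}$ are nonempty}
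\State Construct $\cN_\lambda$
\State $Z\gets Z+D^{-n/2}\val(\cN_\lambda)$ \Comment{Lemma~\ref{lem:integer}}
\EndFor
\State \textbf{return} $Z$
\end{algorithmic}
\end{algorithm}

\end{document}
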